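\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\A}{\mathfrak A}\newcommand{\B}{\mathfrak B}
\newcommand{\M}{\mathfrak M}\newcommand{\N}{\mathfrak N}
\newcommand{\Q}{\mathfrak Q}\newcommand{\HH}{\mathfrak H}
\newcommand{\KK}{\mathfrak K}\newcommand{\LL}{\mathcal L}
\newcommand{\U}{\mathcal U}\newcommand{\V}{\mathcal V}
\newcommand{\mat}{\mathbb M}\newcommand{\free}{\mathbb F}
\newcommand{\E}{\mathbb E}\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}\newcommand{\op}{\mathrm{op}}
\newcommand{\vt}{\mathbin{\bar\otimes}}

\title{Amenability of operator algebras\\ is a Banach space property}
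\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that a $C^*$-algebra which is isomorphic, as a Banach space, to a
complemented subspace of an amenable $C^*$-algebra is amenable. More generally,
the Connes-amenability of a von Neumann algebra depends only on the isomorphism
class of its predual. In particular, $C^*_r(\free_2)$ is not isomorphic to the
CAR algebra, and the preduals of $VN(\free_2)$ and of the hyperfinite
$\mathrm{II}_1$ factor are not isomorphic. For separable $\mathrm{II}_1$ factors
we obtain more: if their preduals are isomorphic, then each embeds into an
amplification of the other or of its opposite. We also prove that a von Neumann
algebra on $\HH$ is Connes-amenable as soon as it is the range of a bounded
projection on $\LL(\HH)$.
\end{abstract}

\noindent{\small 2020 \emph{Mathematics Subject Classification}:
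46L10 (primary), 46B03, 46H25, 46L05, 46L07, 46L52.}

\section{Introduction}

B.\ E.\ Johnson's notion of amenability (\cite{Joh}) is defined through modules
and derivations, and so refers to the product of a Banach algebra. For
$C^*$-algebras it is equivalent to nuclearity (\cite{Con78}, \cite{Haa83}). Its
$w^*$-version, Connes-amenability (\cite{JKR}, \cite{Run}), singles out the
injective von Neumann algebras. In \cite{Run}, V.\ Runde tests these notions
against Banach space theory: he uses the approximation and Radon--Nikod\'ym
properties to rule out amenability, and he detects amenability by
quasi-expectations, i.e.\ bounded bimodule projections. It is natural to ask
whether the product can be forgotten altogether.

\begin{description}
\item[Question 1] Is the amenability of a $C^*$-algebra determined by its
underlying Banach space? Is the Connes-amenability of a von Neumann algebra
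determined by its predual?
\item[Question 2] Is a von Neumann algebra on $\HH$ Connes-amenable if it is a
complemented subspace of $\LL(\HH)$?
\end{description}

Here and below, Banach spaces are called isomorphic if they are linearly
homeomorphic. The following is known:
\begin{itemize}
\item The answer to Question 1 is positive for isometries, which preserve the
Jordan structure (\cite{Kad}), and for complete isomorphisms (\cite{CS1},
\cite{Pis95}).
\item Isomorphisms forget a great deal. All separable nuclear $C^*$-algebras
which are not of type I are isomorphic to the CAR algebra (\cite{Kir}; see also
\cite{Ros}), and the non-injective factor $VN(\free_2)$ is isomorphic to
$\LL(\ell^2)$ (\cite{Pis20}). The preduals of injective algebras are studied in
\cite{HRS}. To our knowledge, it was open even whether $C^*_r(\free_2)$, which
has the metric approximation property (\cite{Haa79}), is isomorphic to the CAR
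algebra.
\item The answer to Question 2 is positive if the projection is a
quasi-expectation (\cite{BP}) or is completely bounded (\cite{CS1},
\cite{Pis95}). For arbitrary bounded projections it is positive for properly
infinite algebras (\cite{CS1}), and for $\mathrm{II}_1$ factors with property
$\Gamma$ (\cite{Chr}) or with non-trivial fundamental group (\cite{CW}).
Moreover, the free group factors are not complemented (\cite{HP}).
\end{itemize}

We answer both questions in full.

\begin{theorem}\label{main}
Let $\M$ and $\N$ be von Neumann algebras such that $\M_*$ is isomorphic to a
complemented subspace of $\N_*$. If $\N$ is Connes-amenable, then so is $\M$.
\end{theorem}

\begin{corollary}\label{maincor}
A $C^*$-algebra which is isomorphic to a complemented subspace of an amenable
$C^*$-algebra is amenable.
\end{corollary}

\begin{theorem}\label{proj}
Let $\N$ be a von Neumann subalgebra of a von Neumann algebra $\M$. If there is
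a bounded projection from $\M$ onto $\N$, then there is one of norm at most one.
In particular, a von Neumann algebra on $\HH$ is Connes-amenable if and only if
it is complemented in $\LL(\HH)$.
\end{theorem}

Theorem \ref{proj} is proved in Section \ref{secproj} and is used in Section
\ref{secinf} for the properly infinite case of Theorem \ref{main}. The finite
case occupies Sections \ref{secmean} and \ref{secfin}. There we prove an
embedding theorem which makes no amenability assumption (Theorem \ref{embed}).

Several ideas are borrowed. Averaging over matrix algebras in combination with
Grothendieck's inequality comes from the cohomology theory of von Neumann
algebras (\cite{SS}, \cite{CS1}). The passage from central states to
expectations goes back to \cite{Con76}; compare also \cite{Pis95} and
\cite{BMO}. Splitting a map into a ``straight'' and a ``transposed'' part is in
the spirit of \cite{Ara} and \cite{HRS}. We do not claim the averaging theorem
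of Section \ref{secmean} as new. As we recall it, a Liouville theorem of this
kind, proved with the same device of an unbounded first-letter multiplier,
underlies a 2026 preprint by OpenAI on the Hochschild cohomology of von Neumann
algebras. We have not been able to consult that text, and we give a complete
proof. For such multipliers, see also \cite{Oz10}.

\section{Operator algebra preliminaries}

A von Neumann algebra is Connes-amenable if and only if it is injective, and a
$C^*$-algebra is amenable if and only if its bidual is injective (see
\cite{Run2}). We use the standard permanence properties (\cite{Tak}). Type I
algebras are injective. Injectivity passes to corners $e\M e$, normal images,
commutants, opposite algebras, products, tensor products with $\LL(\HH)$, ranges
of conditional expectations, and algebras generated by upward directed families.

A bounded linear map between dual spaces is called \emph{normal} if it is
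$w^*$-continuous. Thus $\M_*$ is isomorphic to a complemented subspace of $\N_*$
if and only if there are normal maps $T\colon\M\to\N$ and $S\colon\N\to\M$ with
$ST=\id$. We write $e_{ij}$ for matrix units, and $\|x\|_2=\tau(x^*x)^{1/2}$ if
$\tau$ is a tracial state.

\begin{theorem}[\cite{Haa85}]\label{GT}
Let $u$ be a bounded linear map from a $C^*$-algebra $\A$ into a Hilbert space.
Then there are positive functionals $\phi,\psi$ on $\A$ of norm at most
$\|u\|^2$ such that
\[
 \|ux\|^2\le\phi(x^*x)+\psi(xx^*)\qquad(x\in\A).
\]
If $\A$ is a von Neumann algebra and $u$ is normal, then $\phi$ and $\psi$ can
be chosen normal.
\end{theorem}

We note two consequences. First, a normal map from a von Neumann algebra with a
faithful normal tracial state into a Hilbert space is uniformly
$\|\cdot\|_2$-continuous on bounded sets. Secondly, let
$T\colon\LL(\ell^2(I))\vt\M\to\N$ be bounded, let $x\in\M$ be a contraction, and
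put $y_{ij}=T(e_{ij}\otimes x)$. For each $\chi\in\N_*^+$, Theorem \ref{GT},
applied to $b\mapsto T(b\otimes x)$, gives a positive functional $\rho$ on
$\LL(\ell^2(I))$ with
\begin{equation}\label{entries}
 \chi(y_{ij}^*y_{ij}+y_{ij}y_{ij}^*)\le\rho(e_{ii})+\rho(e_{jj}),
 \qquad\|\rho\|\le4\|T\|^2\|\chi\|.
\end{equation}

\begin{theorem}[\cite{CS2}; see also \cite{Pis95}, \cite{BMO}]\label{cb}
If there is a completely bounded projection from a von Neumann algebra onto a
von Neumann subalgebra, then there is a conditional expectation onto it.
\end{theorem}

We write $L^2(\M)$ for the standard form of $\M$, viewed as a bimodule. Each
$\rho\in\M_*^+$ is the vector functional of a unique vector $\xi=\rho^{1/2}$ in
the positive cone, and the form $(x,y)\mapsto\langle x\xi,\xi y\rangle$ is
positive semidefinite. If $\rho$ is faithful with modular operator $\Delta$,
then $\xi x=\Delta^{1/2}x\xi$, and $\M\xi$ is a core for $\Delta^{1/2}$.

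\begin{lemma}\label{central}
Let $\N\subset\M$ be a unital inclusion of von Neumann algebras. Let
$\omega\ne0$ be a positive functional on $\M$ which is normal on $\N$ and
satisfies $\omega(ax)=\omega(xa)$ for $a\in\N$ and $x\in\M$. Then there are a
non-zero central projection $z\in\N$ and a conditional expectation
$E\colon z\M z\to\N z$. If $\omega$ is normal, then so is $E$.
\end{lemma}

\begin{proof}
Let $z$ be the support of the trace $\omega|_\N$. For positive $x\in z\M z$, the
functional $a\mapsto\omega(xa)$ on $\N z$ lies between $0$ and $\|x\|\omega$. It
therefore equals $\omega(E(x)\,\cdot)$ for a unique positive $E(x)\in\N z$. This
defines $E$.
\end{proof}

\section{Complemented von Neumann algebras}\label{secproj}

The point of the next lemma is that, when the target carries the norm
$\|\cdot\|_2$, averaging removes either of the two terms in Theorem \ref{GT}.

\begin{lemma}\label{key}
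Let $\N\subset\M$ be a unital inclusion, where $\N$ is of type $\mathrm{II}_1$
with a normal tracial state $\tau$. If there is a bounded projection
$P\colon\M\to\N$, then there are a bounded projection $Q\colon\M\to\N$ and a
positive functional $\rho$ on $\M$ such that
\begin{equation}\label{both}
 \|Qx\|_2^2\le\min\{\rho(x^*x),\rho(xx^*)\}\qquad(x\in\M).
\end{equation}
\end{lemma}

\begin{proof}
Choose a unital copy of $\mat_n$ in $\N$, and put
$P_nx=\iint u^*P(uxv)v^*\,du\,dv$, with $u,v$ ranging over its unitary group.
Then $P_n$ is an $\mat_n$-bimodule projection onto $\N$ with $\|P_n\|\le\|P\|$.
Since $\tau(e_{11})=1/n$, the map $x\mapsto\sqrt n\,e_{11}P_nx$ into
$L^2(\N,\tau)$ has norm at most $\|P\|$. Let $\phi,\psi$ be the functionals
which Theorem \ref{GT} provides for it. Then
\[
 \|P_nx\|_2^2=\sum_{k=1}^n\|e_{11}P_n(e_{1k}x)\|_2^2
 \le\frac1n\phi(x^*x)+\frac1n\sum_{k=1}^n\psi(e_{1k}xx^*e_{k1}).
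\]
Hence $\|P_nx\|_2^2\le\|P\|^2\|x\|^2/n+\rho_n(xx^*)$ for a positive functional
$\rho_n$ of norm at most $\|P\|^2$. Multiplying on the right instead gives the
same estimate with a term $\rho_n'(x^*x)$. Let $Q$ and $\rho$ be the pointwise
$w^*$-limits of $P_n$ and $\rho_n+\rho_n'$ along a free ultrafilter.
\end{proof}

\begin{proof}[Proof of Theorem \ref{proj}]
We may assume that the inclusion is unital. A bounded projection $P$ onto $\N$
yields one from $z\M z$ onto $\N z$ for each central projection $z\in\N$, and
expectations for orthogonal $z$'s can be added. By a maximality argument, it is
thus enough to find one non-zero $z$ with an expectation $z\M z\to\N z$. We may
assume that $\N$ is of type I, properly infinite, or of type $\mathrm{II}_1$.
In the first case $\N$ is injective.

If $\N$ is properly infinite, the inclusion is isomorphic to
$\mat_n(\N)\subset\mat_n(\M)$ for each $n$. Averaging $P$ as above gives a map
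$\id_{\mat_n}\otimes Q_n$ of norm at most $\|P\|$, where $Q_n$ is a projection
onto $\N$. A pointwise $w^*$-cluster point of $(Q_n)_n$ is completely bounded,
and Theorem \ref{cb} applies.

Let $\N$ be of type $\mathrm{II}_1$, and choose $\tau$, $Q$, and $\rho$ as in
Lemma \ref{key}. Extend $Q$ to a normal map $\M^{**}\to\N$. By Kaplansky's
density theorem, (\ref{both}) holds on $\M^{**}$. Put
$\xi=\rho^{1/2}\in L^2(\M^{**})$. We claim that
\begin{equation}\label{polar}
 \|Qx\|_2^2\le\langle x\xi,\xi x\rangle\qquad(x\in\M^{**});
\end{equation}
this is a case of the maximality theorem in \cite{PW}. If $e$ is the support of
$\rho$, neither side changes when $x$ is replaced by $exe$. So we may work in
$e\M^{**}e$, where $\rho$ is faithful. There, (\ref{both}) says that
$\|Qx\|_2^2=\langle Dx\xi,x\xi\rangle$ for an operator $D$ with $0\le D\le1$ and
$D\le\Delta$ in the sense of forms. The square root is operator monotone, so
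$D\le D^{1/2}\le\Delta^{1/2}$. This is (\ref{polar}).

On $\N^{**}\subset\M^{**}$, the map $Q$ is the canonical normal epimorphism onto
$\N$. Let $z_0\in\N^{**}$ be its central support. For a unitary $u\in\N$ we have
$Q(uz_0)=u$, so that
\[
 1\le\langle uz_0\xi z_0u^*,\xi\rangle.
\]
Let $\eta$ be the vector of least norm in the closed convex hull of the vectors
$uz_0\xi z_0u^*$. Then $\eta\ne0$, $z_0\eta=\eta$, and $a\eta=\eta a$ for
$a\in\N$. Hence Lemma \ref{central} applies to
$\omega(x)=\langle x\eta,\eta\rangle$.
\end{proof}

\section{Preduals of properly infinite algebras}\label{secinf}

We require two facts about an arbitrary von Neumann algebra $\N$.
\begin{description}
\item[(W1)] A relatively weakly compact subset of $\N_*$ tends to zero uniformly
along every bounded $\sigma$-strong$^*$ null net in $\N$ (\cite{Ake}).
\item[(W2)] Every bounded sequence in $\N_*$ has a subsequence of the form
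$(\phi_i'+\phi_i'')_i$, where $\{\phi_i'\}_i$ is relatively weakly compact and
$\phi_i''=p_i\phi_i''p_i$ for mutually orthogonal projections $p_i\in\N$
(\cite{Ran}, \cite{RX}).
\end{description}
We also use, here and in Section \ref{secfin}, the identity
\begin{equation}\label{split}
 y-ayb^*-bya^*=(1-a)y(1-a^*)+\bigl[ay(1-b^*)+(1-b)ya^*-aya^*\bigr].
\end{equation}

\begin{proposition}\label{infinite}
Theorem \ref{main} holds if $\M$ is properly infinite.
\end{proposition}

\begin{proof}
Since $\M\cong\LL(\ell^2)\vt\M$, there are normal maps
$T\colon\LL(\ell^2)\vt\M\to\N$ and $S\colon\N\to\LL(\ell^2)\vt\M$ with $ST=\id$.
Put $T_{ij}x=T(e_{ij}\otimes x)$, and let $S_{ij}y\in\M$ be the $(i,j)$ entry of
$Sy$. Let $\M$ act on $\KK$, and let $F\subset\M_*$ be a subspace with a finite
basis $f_1,\dots,f_d$. We construct a bilinear form on $\LL(\KK)\times F$, of
norm at most $2\|S\|\|T\|$, which agrees with the duality on $\M\times F$. A
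cluster point of these forms, as $F$ increases, is a bounded projection from
$\LL(\KK)$ onto $\M$, so that Theorem \ref{proj} completes the proof.

\emph{Step 1.} Apply Theorem \ref{GT} to the rows and the columns of the
matrices $[f_a(S_{ij}y)]_{i,j}$. We obtain a bounded sequence $(\phi_k)_k$ in
$\N_*^+$ with
\[
 |f_a(S_{ij}y)|^2\le\phi_k(y^*y+yy^*)\qquad(y\in\N,\ k\in\{i,j\},\ a\le d).
\]
After passing to a subsequence of the indices, write $\phi_k=\phi_k'+\phi_k''$
with projections $p_k$ as in (W2). Fix $x\in\M$, and let $i,j\to\infty$ with
$i\ne j$. By (\ref{entries}), $T_{ij}x\to0$ in the $\sigma$-strong$^*$ topology.
Use (\ref{split}) with $y=T_{ij}x$, $a=p_i$, and $b=p_j$. The first term on the
right is annihilated on both sides by $p_i$, the bracket is annihilated on both
sides by $p_j$, and both tend to zero $\sigma$-strong$^*$. Using $\phi_i$ for
the first term and $\phi_j$ for the bracket, we get from (W1) that
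\[
 f\bigl(S_{ij}(p_i(T_{ij}x)p_j+p_j(T_{ij}x)p_i)\bigr)\to f(x)\qquad(f\in F).
\]
Now replace $\N$ by $\N\oplus\N^\op$, $T$ by $(T,T)$, $p_i$ by $(p_i,p_i)$, and
$S$ by $(y,y')\mapsto Sy+Sy'$. This at most doubles $\|S\|$, and we have
\begin{equation}\label{straight}
 f\bigl(S_{ij}(p_i(T_{ij}x)p_j)\bigr)\to f(x)\qquad(x\in\M,\ f\in F).
\end{equation}

\emph{Step 2.} For $f\in F$, put $S_fy=[f(S_{ij}(p_iyp_j))]_{i,j}$. Averaging
over independent signs on the rows and on the columns shows that $S_f$ is a
normal map $\N\to\LL(\ell^2)$ of norm at most $\|S\|\|f\|$. Its completely
bounded norm is the same, by the argument of \cite{Smi}. Indeed, write two
finitely supported unit vectors as $(s_ia_{ki})_{k,i}$ and $(t_jb_{lj})_{l,j}$,
where $s$ and $t$ are unit vectors, $\sum_k|a_{ki}|^2\le1$, and
$\sum_l|b_{lj}|^2\le1$. Then
\[
 \sum_{i,j,k,l}s_ia_{ki}\,t_jb_{lj}\,(S_fy_{kl})_{ij}=\sum_{i,j}s_it_j(S_fy)_{ij},
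\]
where $y=\sum_{k,l}(\sum_ia_{ki}p_i)y_{kl}(\sum_jb_{lj}p_j)$ has norm at most
$\|[y_{kl}]\|$.

Let $\N$ act on $\HH=L^2(\N)\otimes\ell^2$, which contains every countably
generated normal $\N$-module. The representation theorem for completely bounded
maps (\cite{Pau}), cut down to its normal part, gives vectors
$\alpha_i(f),\beta_j(f)\in\HH$ with
\begin{equation}\label{vectors}
 f(S_{ij}(p_iyp_j))=\langle y\beta_j(f),\alpha_i(f)\rangle,\qquad
 \sup_{i,j}\|\alpha_i(f)\|\|\beta_j(f)\|\le\|S\|\|f\|.
\end{equation}
Let $\theta_i$ be the sum of the vector functionals of $\alpha_i(f_a)$ and
$\beta_i(f_a)$, $a\le d$, on the commutant $\N'$. Passing to a further
subsequence, split $\theta_i=\theta_i'+\theta_i''$ as in (W2), with orthogonal
projections $q_i\in\N'$.

\emph{Step 3.} Let $\U$ and $\V$ be free ultrafilters containing the even and
the odd integers, respectively. The algebra $\N'$ acts coordinatewise on the
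ultrapowers $\HH_\U$ and $\HH_\V$. Let $\mathcal E$ be the space of bounded
$\N'$-module maps $\HH_\V\to\HH_\U$. Define $\Theta\colon\M\to\mathcal E$ by
\[
 \langle\Theta(x)(\beta_j)_j,(\alpha_i)_i\rangle
 =\lim_{i\to\U}\lim_{j\to\V}\langle(T_{ij}x)\beta_j,\alpha_i\rangle.
\]
Then $\|\Theta\|_{cb}\le\|T\|$. To see this, take $[x_{kl}]\in\mat_n(\M)$,
distinct indices $i_1,\dots,i_n$, distinct indices $j_1,\dots,j_n$, and vectors
$\alpha^k,\beta^l\in\HH$. With independent random signs $\eps_k,\eps_l'$, the
sum $\sum_{k,l}\langle(T_{i_kj_l}x_{kl})\beta^l,\alpha^k\rangle$ equals
\[
 \E\Bigl\langle T\Bigl(\sum_{k,l}\eps_k\eps_l'\,e_{i_kj_l}\otimes x_{kl}\Bigr)
 \sum_l\eps_l'\beta^l,\ \sum_k\eps_k\alpha^k\Bigr\rangle.
\]
Its modulus is at most
$\|T\|\|[x_{kl}]\|(\sum\|\alpha^k\|^2)^{1/2}(\sum\|\beta^l\|^2)^{1/2}$. Now take
the limits, first in the $j$'s and then in the $i$'s.

Put $\alpha(f)=(\alpha_i(f))_i\in\HH_\U$, $\beta(f)=(\beta_j(f))_j\in\HH_\V$, and
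\[
 B(z,f)=\langle z\beta(f),\alpha(f)\rangle\qquad(z\in\mathcal E,\ f\in F).
\]
By (\ref{straight}) and (\ref{vectors}), $B(\Theta(x),f)=f(x)$ and
$|B(z,f)|\le\|S\|\|z\|\|f\|$.

We check that $B$ is linear in $f$. By (\ref{vectors}), a linear relation among
$r$ elements of $F$ gives sequences $\alpha_i,\beta_j$ in $\HH^r$ with
$\langle y\beta_j,\alpha_i\rangle=0$ for all $y\in\N$ and all $i,j$. The
projection onto the closed $\N$-module generated by the $\beta_j$ lies in
$\mat_r(\N')$, fixes every $\beta_j$, and annihilates every $\alpha_i$. As
$z\otimes1$ intertwines the actions of $\mat_r(\N')$, we get
$\langle(z\otimes1)(\beta_j)_j,(\alpha_i)_i\rangle=0$. This is the corresponding
relation for $B(z,\cdot)$.

\emph{Step 4.} Let $P_\U$ and $P_\V$ be the projections onto the subspaces on
which $\N'$ acts normally. We claim that
\begin{equation}\label{normalpart}
 B(z,f)=B(P_\U zP_\V,f)\qquad(z\in\mathcal E,\ f\in F).
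\end{equation}
By linearity we may take $f=f_a$. Write $\alpha(f)=\alpha^0+\alpha^1$ with
$\alpha^1=(q_i\alpha_i(f))_i$, and likewise $\beta(f)=\beta^0+\beta^1$. For
positive $c\in\N'$, (W1) gives
\[
 \langle c\alpha^0,\alpha^0\rangle\le\lim_\U\theta_i'((1-q_i)c(1-q_i))
 =\lim_\U\theta_i'(c),
\]
and the right hand side is normal in $c$. So $P_\U\alpha^0=\alpha^0$, and
similarly $P_\V\beta^0=\beta^0$. Let $e_k$ be the sum of the $q_i$ over even
$i\ge k$. Then $e_k\alpha^1=\alpha^1$, $e_k\beta^1=0$, and $e_k\beta^0\to0$.
Hence $\langle z\beta(f),\alpha^1\rangle=0$. Using odd indices, we get
$\langle z\beta^1,\alpha^0\rangle=0$. Thus
$B(z,f)=\langle z\beta^0,\alpha^0\rangle$ for all $z\in\mathcal E$, which proves
(\ref{normalpart}).

Finally, $P_\U\mathcal EP_\V$ is an off-diagonal corner of the commutant of a
normal representation of $\N'$, and this commutant is injective. By the
Arveson--Wittstock theorem, $P_\U\Theta(\cdot)P_\V$ extends to a map
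$\tilde\Theta\colon\LL(\KK)\to P_\U\mathcal EP_\V$ of norm at most $\|T\|$. The
form $(b,f)\mapsto B(\tilde\Theta(b),f)$ is as required.
\end{proof}

\section{A mean on the unitary group}\label{secmean}

A finite algebra contains no infinite array of matrix units, and we replace that
array by a random walk. In this section, $\M$ is of type $\mathrm{II}_1$ with
separable predual and a faithful normal tracial state $\tau$, and $\M^\U$ is a
tracial ultrapower. We write $\mu^n$ for convolution powers.

\begin{lemma}\label{walk}
There are even integers $n_k\to\infty$ and a symmetric, countably supported
probability measure $\mu$ on the unitary group of $\M$ such that:
\begin{enumerate}
\item $\mu(\{1\})\ge\frac12$, and the group $\Lambda$ generated by the support
of $\mu$ is $\|\cdot\|_2$-dense in the unitary group.
\item If $w_1,\dots,w_d$ are independent with law $\mu^{n_k}$, then
$\tau(\gamma(w_1,\dots,w_d)a)\to0$ in probability as $k\to\infty$, for each
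$\gamma\in\free_d\setminus\{1\}$ and $a\in\M$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{Pop}, an ultrapower of a separable $\mathrm{II}_1$ factor contains a
free family of Haar unitaries which is free from the factor. Apply this in each
fibre of the central decomposition of $\M$, choosing measurably from a countable
fibrewise dense set of unitaries. It follows that finitely many mixed moments of
a family of Haar unitaries, free from each other and from $\M$ over the centre,
can be approximated by unitaries in $\M$.

Let $(a_k)_k$ be dense in the unitary group. Put $t_k=2^{-k^2-1}$,
$n_k=2^{k^2+k}$, and $J_k=kn_k^2$. Inductively choose unitaries
$v_{k,1},\dots,v_{k,J_k}\in\M$ as follows: every word of length at most $kn_k+1$
in these, in $a_1,\dots,a_k$, in the earlier $v$'s, and in their inverses has
trace within $1/k$ of the value it has when the $v_{k,j}$ are replaced by such a
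free family. Let $\mu$ spread the mass $t_k$ evenly over the \emph{level $k$
letters} $a_k^{\pm1},v_{k,1}^{\pm1},\dots,v_{k,J_k}^{\pm1}$, and put the
remaining mass at $1$. Then (i) holds.

We have $n_kt_k\to\infty$, $n_k\sum_{l>k}t_l\to0$, and $n_k^2/J_k\to0$. So, with
probability tending to one, no $w_i$ contains a letter of level greater than
$k$, each contains a letter of level $k$, and the level $k$ letters occurring in
$w_1,\dots,w_d$ are $v_{k,j}^{\pm1}$ with distinct $j$. In the free model, such
$w_1,\dots,w_d$ are again Haar unitaries, free from each other and from $\M$
over the centre. This gives (ii) for $a=a_l$, and hence for all $a$.
\end{proof}

Fix $\mu$. A \emph{limit mean} is a $w^*$-cluster point $m$ of $(\mu^n)_n$ in
$\ell^\infty(\Lambda)^*$. We write $m_gF(g)$ for its value at $F$, taken in the
$w^*$-sense if $F$ has values in a dual space. Since $\mu(\{1\})\ge\frac12$, we
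have $\|\mu^{n+1}-\mu^n\|_1\to0$, so that $m*\mu=m$.

Lemma \ref{walk} is used through the following \emph{selection}. Suppose that,
for each $d$ and $k$, an event concerning $w_1,\dots,w_d$ is given, and that for
fixed $d$ its probability stays bounded away from zero as $k\to\infty$. For each
$d$, choose $k$ large and an outcome $w_1^{[d]},\dots,w_d^{[d]}$ in this event.
By Lemma \ref{walk}(ii), this can be done in such a way that the unitaries
$y_i=(w_i^{[d]})_d\in\M^\U$ satisfy
\begin{equation}\label{free}
 \tau(\gamma(y_1,y_2,\dots)a)=0\qquad
 (\gamma\in\free_\infty\setminus\{1\},\ a\in\M).
\end{equation}
They then generate a copy of $VN(\free_\infty)$, and we identify words with
their values. For $z$ in this copy and $b\in\M$, we have
$\|zb\|_2=\|z\|_2\|b\|_2$.

Call a non-trivial reduced word \emph{simple} if it involves no generator twice,
and let $\operatorname{sgn}\gamma=\pm1$ be the exponent of its last letter. For
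fixed $d$, put $W_0=1$ and
\[
 W_r=(2d)^{-r/2}\sum\gamma,\qquad
 W_r'=(2d)^{-r/2}\sum(\operatorname{sgn}\gamma)\gamma\qquad(r\ge1),
\]
where the sums run over the simple words of length $r$ in $y_1,\dots,y_d$. Put
$s=W_1$ and $t=W_1'$. Let $\nu$ be the semicircle law on $[-2,2]$. Its
orthonormal polynomials are given by $U_0=1$, $U_1=X$, and
$U_{r+1}=XU_r-U_{r-1}$.

\begin{lemma}\label{cheb}
We have $\|s\|,\|t\|\le2$ and $\|W_r\|\le r+1$. As $d\to\infty$,
\[
 \|U_r(s)-W_r\|_2\to0\quad\text{and}\quad\|U_r(s)t-W_{r+1}'\|_2\to0.
\]
Consequently, $\tau(q(s))\to\int q\,d\nu$ and
$\|q(s)t\|_2\to\|q\|_{L^2(\nu)}$ for every polynomial $q$.
\end{lemma}

\begin{proof}
The norm estimates are Haagerup's inequality (\cite{Haa79}). In $W_rs$, the
terms in which the new letter has a new index sum to $W_{r+1}$. Those in which
it cancels the last letter sum to $\frac{d-r+1}{d}W_{r-1}$. The remaining terms
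are distinct reduced words, and their sum has squared $\|\cdot\|_2$-norm at most
$r/d$. The same applies to $W_rt$, with $W_{r+1}'$ in place of $W_{r+1}$, except
that the terms with cancellation sum to zero. The limits follow by induction.
The last assertion holds because $(W_r)_r$ and $(W_r')_r$ are asymptotically
orthonormal.
\end{proof}

\begin{theorem}\label{liouville}
Let $m$ be a limit mean, and let $\Psi\colon\M\to\M$ be normal. Then
\[
 m_g\,g^*\Psi(gx)=x\;m_g\,g^*\Psi(g)\qquad(x\in\M).
\]
\end{theorem}

\begin{proof}
Denote the left hand side by $\bar\Psi(x)$. Like $\Psi$, the map $\bar\Psi$ is
bounded, and uniformly $\|\cdot\|_2$-continuous on bounded sets. Put
$h(g)=g^*\bar\Psi(g)$. From $m*\mu=m$ we get $h(g)=\sum_u\mu(u)h(ug)$. So, if
$u_1,u_2,\dots$ are independent with law $\mu$, then $h(u_n\cdots u_1)$ is a
bounded martingale. It converges in mean square, with respect to $\|\cdot\|_2$,
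to a random element $h_\infty$ of a ball of $\M$. It suffices to show that
$h_\infty$ is almost surely constant. For then $h$ is constant on $\Lambda$, and
the theorem follows by density.

Let $h^+$ and $h^-$ lie in the support of the law of $h_\infty$. Write
$w_i=(w_i^-)^{-1}w_i^+$, where all $w_i^\pm$ are independent with law
$\mu^{n_k/2}$. Let $\gamma$ be a simple word of length $r$ whose last letter is
the $i$-th generator with exponent $\pm1$. As $\mu$ is symmetric,
$\gamma(w_1,\dots,w_d)$ is a $\mu$-walk of length $rn_k$ whose first $n_k/2$
steps form $w_i^\pm$. Hence
$\E\|h(\gamma(w_1,\dots,w_d))-h(w_i^\pm)\|_2^2\to0$ as $k\to\infty$. The event
\[
 \|h(\gamma(w_1,\dots,w_d))-h^{\operatorname{sgn}\gamma}\|_2\le1/d
 \quad\text{for all simple }\gamma\in\free_d
\]
therefore has probability bounded away from zero. Make the selection with these
events.

The map $x\mapsto\bar\Psi(x)-\frac12x(h^++h^-)$ induces a bounded map $\Xi$ on
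$\M^\U$ which is uniformly $\|\cdot\|_2$-continuous on bounded sets. With
$b=\frac12(h^+-h^-)$, we have $\Xi(\gamma)=(\operatorname{sgn}\gamma)\gamma b$
for all simple words. Thus $\Xi(W_r)=W_r'b$ for $r\ge1$. For a polynomial $f$,
define
\[
 (Df)(X)=\int\frac{f(X)-f(Y)}{X-Y}\,d\nu(Y).
\]
The recursion for $U_r$ gives $DU_0=0$ and $DU_r=U_{r-1}$. So Lemma \ref{cheb}
shows that, as $d\to\infty$,
\[
 \Bigl\|\Xi(f(s))-\Bigl(\int f\,d\nu\Bigr)\Xi(1)-(Df)(s)\,t\,b\Bigr\|_2\to0.
\]
Multiply on the left by $q(s)$, where $q$ is a polynomial. In the limit we get
\[
 \|q\,Df\|_{L^2(\nu)}\|b\|_2\le2\|\Xi\|\,\|f\|_\infty\|q\|_{L^2(\nu)},
\]
with the supremum taken over $[-2,2]$. As $q$ is arbitrary,
$|Df(0)|\,\|b\|_2\le2\|\Xi\|\|f\|_\infty$. Now let $f$ run through odd
increasing polynomials on $[-2,2]$ which are bounded by one and tend to the sign
function. Then $Df(0)=\int f(Y)Y^{-1}\,d\nu(Y)\to\infty$ by Fatou's lemma. Hence
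$b=0$.
\end{proof}

By a \emph{partition} we mean a finite family of projections with sum $1$.

\begin{lemma}\label{partition}
Let $A$ be a normal map from $\M$ into a Hilbert space such that
$\int\|A(g)\|^2\,d\mu^n(g)\to0$. Then, for each $\eps>0$, there is a partition
$(p_j)_j$ in $\M$ with $\sum_j\|A(p_j)\|^2<\eps$.
\end{lemma}

\begin{proof}
A simple word of length $r$ in $w_1,\dots,w_d$ has law $\mu^{rn_k}$. We can
therefore make the selection so that the map $A^\U$ induced on $\M^\U$ vanishes
on all simple words. By Lemma \ref{cheb} and uniform continuity,
\[
 A^\U(f(s))\to\Bigl(\int f\,d\nu\Bigr)A(1)\qquad(d\to\infty)
\]
for polynomials $f$. By bounded approximation in $L^2(\nu)$, the same holds for
indicator functions of intervals. Divide $[-2,2]$ into $J$ intervals of equal
$\nu$-measure. The corresponding spectral projections $p_j$ of $s$ satisfy
$\sum_j\|A^\U(p_j)\|^2\to\|A(1)\|^2/J$. Take $J$ and then $d$ large, and lift
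this partition to $\M$.
\end{proof}

\section{Preduals of type $\mathrm{II}_1$ algebras}\label{secfin}

Our aim is the following theorem.

\begin{theorem}\label{embed}
Let $\M$ be of type $\mathrm{II}_1$ with separable predual, and let $\N$ be any
von Neumann algebra such that $\M_*$ is isomorphic to a complemented subspace of
$\N_*$. Then a non-zero corner of $\M$ is $^*$-isomorphic to the range of a
normal conditional expectation on a corner of $(\N\oplus\N^\op)\vt\LL(\HH)$, for
some Hilbert space $\HH$.
\end{theorem}

We begin with a finite substitute for (W2).

\begin{lemma}\label{threshold}
For $L,\eps>0$ there is $K=K(L,\eps)$ with the following property. If
$\chi,\phi_1,\dots,\phi_J\in\N_*^+$ and $\sum_j\|\phi_j\|\le L$, then there are
projections $c_j\in\N$ such that $\sum_j\chi(c_j)\le K$ and
\[
 \sum_j\phi_j((1-c_j)z_j(1-c_j))\le\eps\sum_j\chi(z_j)+\eps\max_j\|z_j\|
\]
for all positive $z_1,\dots,z_J\in\N$.
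\end{lemma}

\begin{proof}
For $\lambda>0$, let $c_j$ be the support of $(\phi_j-\lambda\chi)_+$, and put
$F(\lambda)=\sum_j\|(\phi_j-\lambda\chi)_+\|\in[0,L]$. Evaluating
$\phi_j-\frac\lambda2\chi$ at $c_j$ shows that
$F(\lambda/2)-F(\lambda)\ge\frac\lambda2\sum_j\chi(c_j)$. Let
$r=\lceil4L/\eps\rceil$. For one of the values
$\lambda=2^{-1}\eps,\dots,2^{-r}\eps$, we thus have
$2\lambda\sum_j\chi(c_j)\le\eps$. In particular, $\sum_j\chi(c_j)\le2^r$.
Finally, for $z\ge0$,
\[
 \phi_j((1-c_j)z(1-c_j))\le\lambda\chi((1-c_j)z(1-c_j))
 \le2\lambda\chi(z)+2\lambda\|z\|\chi(c_j).\qedhere
\]
\end{proof}

The next proposition removes the transposed part of a factorization, as well as
its high modular frequencies.

\begin{proposition}\label{regular}
Under the hypotheses of Theorem \ref{embed}, there are a non-zero corner $\M_0$
of $\M$ with a faithful normal tracial state $\tau$, a corner $\N_0$ of some
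$\mat_n(\N\oplus\N^\op)$ with a faithful normal positive functional $\psi$, a
constant $L$, and normal maps $T\colon\M_0\to\N_0$ and $S\colon\N_0\to\M_0$ with
the following properties. For all $y\in\N_0$ and all contractions $x\in\M_0$:
\begin{enumerate}
\item $\|STx-x\|_2\le\frac15$.
\item $\|Sy\|_2^2\le\psi(y^*y)$ and $\|S(T(x)y)\|_2^2\le\psi(yy^*)$.
\end{enumerate}
Moreover:
\begin{enumerate}\setcounter{enumi}{2}
\item For each projection $p\in\M_0$ there is $\phi_p\in(\N_0)_*^+$ with
$\|\phi_p\|\le L\tau(p)$ such that, for all contractions $x\in\M_0$ and
$c\in\N_0$,
\[
 \|S(T(x)c)p\|_2^2\le\phi_p(c^*T(x)^*T(x)c)+\tfrac1{100}\tau(p).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Take normal maps $T^0\colon\M\to\N$ and $S^0\colon\N\to\M$ with $S^0T^0=\id$,
$\|S^0\|=1$, and $\|T^0\|=C$. Since $\M_*$ is separable, we may replace $\N$ by
a $\sigma$-finite corner. We shall choose $\eps>0$ small, depending on $C$, and
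then $n$ large. Write $\M=\mat_{2n}(\M_0)$. Put $T_{ij}x=T^0(e_{ij}\otimes x)$,
and let $S_{ij}y\in\M_0$ be the $(i,j)$ entry of $S^0y$. Throughout, $i$ ranges
over $1,\dots,n$ and $j$ over $n+1,\dots,2n$.

\emph{Step 1.} Apply Theorem \ref{GT} to the rows and columns of $S^0y$. We get
$\phi_1,\dots,\phi_{2n}\in\N_*^+$ of norm at most $2$ such that, with
$\ell_k(y)=\phi_k(yy^*)^{1/2}$,
\begin{equation}\label{rowcol}
 \|S_{ij}y\|_2\le\ell_k(y)+\ell_k(y^*)\qquad(y\in\N,\ k\in\{i,j\}).
\end{equation}
Note that $\ell_k(yb)\le\ell_k(y)\|b\|$. Apply Lemma \ref{threshold} to the
functionals $\phi_k/n$ and to $\chi=\frac1n\sum_k\phi_k$. This gives projections
$c_k$ and the constant $K=K(4,\eps)$. Let $e$ be the spectral projection of
$\sum_kc_k$ for $[0,K/\eps]$, and put $a_k=ec_k$. Then
\[
 \sum_ka_ka_k^*\le K/\eps\quad\text{and}\quad\chi(1-e)\le\eps.
\]

Fix a contraction $x$, and put $y_{ij}=T_{ij}x$. Call an array indexed by
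$(i,j)$ \emph{small} if the mean of its squares is at most $C'(\eps+K/n)$, where
$C'$ depends only on $C$. Let $z_k$ be the mean of
$y_{ij}^*y_{ij}+y_{ij}y_{ij}^*$ over the $n$ pairs $(i,j)$ which contain $k$. By
(\ref{entries}), $\sum_k\chi(z_k)\le32C^2$. Hence Lemma \ref{threshold} shows
that
\[
 \ell_k((1-c_k)y_{ij})\quad\text{and}\quad\ell_k((1-c_k)y_{ij}^*)
 \qquad(k=i\text{ or }k=j)
\]
are small. The arrays $\ell_i(1-e)$ and $\ell_j(1-e)$ are small because
$\chi(1-e)\le\eps$, and $\ell_j(c_i)$ is small because $\sum_i\chi(c_i)\le K$.
Now $1-a_k=(1-e)+e(1-c_k)$, and $\ell_k(ez)\le\ell_k(z)+\|z\|\ell_k(1-e)$.
Therefore
\[
 \ell_k((1-a_k)y_{ij}),\quad\ell_k((1-a_k)y_{ij}^*)\quad(k=i\text{ or }k=j),
 \quad\text{and}\quad\ell_j(a_i)
\]
are small. Use (\ref{split}) with $y=y_{ij}$, $a=a_i$, and $b=a_j$. Estimate the
first term on the right by (\ref{rowcol}) with $k=i$, and the three terms in the
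bracket with $k=j$. For suitable $\eps$ and all large $n$, we obtain
\[
 \Bigl\|x-\frac1{n^2}\sum_{i,j}S_{ij}(a_iy_{ij}a_j^*+a_jy_{ij}a_i^*)\Bigr\|_2
 \le\frac1{10},
\]
uniformly in $x$. From now on $\eps$ is fixed.

As before, pass to $\N\oplus\N^\op$, replacing $T^0$ by $(T^0,T^0)$, $S^0$ by
$(y,y')\mapsto S^0y+S^0y'$, and $a_k$ by $(a_k,a_k^*)$. The bound on
$\sum_ka_ka_k^*$ is preserved. Put $\N_0=\mat_n(\N\oplus\N^\op)$, denote its
diagonal matrix units by $e_1,\dots,e_n$, and define
\[
 T_1x=\frac1n[T_{ij}x]_{i,j},\qquad
 S_1[y_{ij}]=\frac1n\sum_{i,j}S_{ij}(a_iy_{ij}a_j^*).
\]
For contractions $x$ we then have $\|T_1x\|\le C$ and
\begin{equation}\label{flat}
 \|S_1T_1x-x\|_2\le\tfrac1{10},\qquad
 \|e_rT_1(x)\|,\ \|T_1(x)e_r\|\le Cn^{-1/2}\quad(r\le n).
\end{equation}

\emph{Step 2.} Averaging over signs shows that
$[y_{ij}]\mapsto[S_{ij}(a_iy_{ij}a_j^*)]$ has norm at most $K_1=2K/\eps$, a
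constant independent of $n$. Put
$R_iy=n^{-1/2}\sum_jS_{ij}(a_iy_{ij}a_j^*)$. Then the column $(R_iy)_i$ has norm
at most $K_1\|y\|$, we have $R_iy=R_i(e_iy)$, and $S_1=n^{-1/2}\sum_iR_i$. For a
projection $p\in\M_0$, apply Theorem \ref{GT} to $y\mapsto((R_iy)p)_i$, evaluate
at $e_iy$, and sum over $i$. This gives $\rho_p\in(\N_0)_*^+$ with
$\|\rho_p\|\le2K_1^2\tau(p)$ and
\begin{equation}\label{onesided}
 \|S_1(y)p\|_2^2\le\sum_i\|(R_iy)p\|_2^2
 \le\rho_p(y^*y)+\sum_r\rho_p(e_ryy^*e_r).
\end{equation}
Interchanging rows and columns gives $\rho'$ with $\|\rho'\|\le2K_1^2$ and
$\|S_1y\|_2^2\le\rho'(yy^*)+\sum_r\rho'(e_ry^*ye_r)$. Let
$\psi=\sum_re_r(\rho_1+\rho'+\omega)e_r$, where $\omega$ is a faithful normal
state. Then $\|\psi\|\le4K_1^2+1$ and $\rho_1+\rho'\le n\psi$, and the $e_r$ lie
in the centralizer of $\psi$. Hence
\begin{equation}\label{twoforms}
 \|S_1y\|_2^2\le\min\{n\psi(y^*y)+\psi(yy^*),\ \psi(y^*y)+n\psi(yy^*)\}.
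\end{equation}

\emph{Step 3.} Let $\xi=\psi^{1/2}$, and let $\Delta$, $J$, and $\sigma_t$ be
the modular data of $\psi$. Fix a smooth, compactly supported function
$\mathbb R\to[0,1]$ which equals $1$ on $[-1,1]$, and let $F$ be its dilate by
$\log n$. Then $F(\lambda)=\int k(t)e^{it\lambda}\,dt$, where $\kappa=\|k\|_1$
does not depend on $n$. Put
\[
 Vy=\int k(t)\sigma_t(y)\,dt,\qquad T=VT_1,\qquad S=S_1V.
\]
The map $V$ is normal, commutes with multiplication by the $e_r$, and satisfies
$V(y)\xi=F(\log\Delta)y\xi$.

By (\ref{twoforms}), $y\xi\mapsto S_1y$ extends continuously to the domain of
$\Delta^{1/2}$, with $\|S_1\eta\|_2^2$ bounded by both
$n\|\eta\|^2+\|\Delta^{1/2}\eta\|^2$ and
$\|\eta\|^2+n\|\Delta^{1/2}\eta\|^2$. The vector $(y-V^2y)\xi$ is the sum of two
vectors with spectral supports in $[n,\infty)$ and in $[0,1/n]$. Use the first
bound for the former and the second bound for the latter. This gives
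\[
 \|S_1(y-V^2y)\|_2^2\le4\psi(y^*y+yy^*).
\]
For $y=T_1x$, the right hand side is at most $8C^2\|\psi\|/n$, by (\ref{flat})
and because $\psi=\sum_re_r\psi e_r$. So (i) holds for large $n$.

Next, $V(y)^*V(y)\le\kappa\int|k(t)|\sigma_t(y^*y)\,dt$. Put
$\phi_p=\kappa\int|k(t)|\,\rho_p\circ\sigma_t\,dt$ and $L=2\kappa^2K_1^2$. For
$y=T(x)c$ we have $\|e_rV(y)\|\le\kappa^2Cn^{-1/2}$. So (\ref{onesided}),
applied to $V(y)$, gives (iii) for large $n$. Fix such an $n$.

Since $F$ has compact support, (\ref{twoforms}) shows that $\|Sy\|_2^2$ is
bounded by a multiple of $\psi(y^*y)$ and by a multiple of $\psi(yy^*)$.
Moreover, $e^{\lambda/2}F(\lambda)$ is the Fourier transform of an integrable
function. Hence $\Delta^{1/2}T(x)\xi=b\xi$, where $b\in\N_0$ is bounded
uniformly over contractions $x$. Then $T(x)^*\xi=JbJ\xi$, so that
\[
 \psi(T(x)yy^*T(x)^*)=\|JbJy^*\xi\|^2\le\|b\|^2\psi(yy^*).
\]
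Multiplying $\psi$ by a large constant, we obtain (ii).
\end{proof}

We now average twice. The first average produces a map which is bounded both on
the algebras and on their preduals. For such a map, Theorem \ref{liouville}
applies to a positive definite expression, and the second average is completely
positive.

\begin{proof}[Proof of Theorem \ref{embed}]
Take the data of Proposition \ref{regular}, and write $\M$ and $\N$ for $\M_0$
and $\N_0$. Choose $\mu$ and $\Lambda$ for this $\M$ as in Section
\ref{secmean}, and put $\xi=\psi^{1/2}\in L^2(\N)$.

\emph{Step 1.} Fix a limit mean $m$. By Theorem \ref{liouville}, there is a
bounded linear map $\Gamma\colon\N\to\M$ with
\begin{equation}\label{Gamma}
 m_g\,g^*S(T(gx)c)=x\Gamma(c)\qquad(x\in\M,\ c\in\N).
\end{equation}
By Proposition \ref{regular}(ii), $\|\Gamma(c)\|_2^2\le\psi(cc^*)$. We claim
that there are $\varphi\in\N_*^+$ with support $e$, a vector
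$\zeta\in L^2(\N)$, and a normal map $R\colon\M\to e\N$ such that
\begin{equation}\label{factor}
 \tau(x\Gamma(c))=\varphi(R(x)c)=\langle c\xi,R(x)^*\zeta\rangle
 \qquad(x\in\M,\ c\in\N).
\end{equation}

By Proposition \ref{regular}(ii), $\tau(g^*Sy)=\langle y\xi,\eta_g\rangle$ with
$\|\eta_g\|\le1$. Let $\KK$ be the Hilbert space obtained from the bounded
functions $\Lambda\to L^2(\N)$ and the inner product
$m_g\langle\cdot,\cdot\rangle$. The commutant $\N'$ acts pointwise on $\KK$. For
$x\in\M$, the map $\mathbf T(x)\colon\beta\mapsto(T(gx)\beta)_g$ is an
$\N'$-module map from $L^2(\N)$ into $\KK$. Its range therefore lies in the
subspace on which $\N'$ acts normally. The component of $(\eta_g)_g$ in this
subspace defines a normal functional on $\N'$. So it has the form $Z\zeta_0$,
where $\zeta_0\in L^2(\N)$ and $Z\colon L^2(\N)\to\KK$ is a partially isometric
$\N'$-module map. Then $Z^*\mathbf T(x)\in\N$ and, by (\ref{Gamma}),
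\[
 \tau(x\Gamma(c))=\langle Z^*\mathbf T(x)c\xi,\zeta_0\rangle.
\]
By polar decomposition, $\langle y\xi,\zeta_0\rangle=\varphi(vy)$ and
$\varphi(y)=\langle y\xi,v\zeta_0\rangle$, where $\varphi\ge0$ and $v\in\N$ is a
partial isometry with $vv^*=e$. Put $R(x)=vZ^*\mathbf T(x)$ and
$\zeta=v\zeta_0$. This gives (\ref{factor}). The functionals $\varphi(\cdot\,c)$
separate the points of $e\N$, so (\ref{factor}) shows that $R$ is normal. It
also shows that $\Gamma$ is normal.

Since $\varphi$ is faithful on $e\N e$, for each $\chi\in\N_*^+$ and $\eps>0$
there is $L'$ with
\begin{equation}\label{ac}
 \chi(z)\le\eps\|z\|+L'\varphi(z)\qquad(0\le z\in e\N e).
\end{equation}

\emph{Step 2.} We show that there is a limit mean $m'$ with
\begin{equation}\label{delta}
 \delta:=m'_g\,\varphi(R(g)R(g)^*)>0.
\end{equation}
Let $(p_j)_j$ be any partition in $\M$. Choose $\eps$ with
$\eps\|T\|^2(\|\psi\|+1)\le\frac3{100}$. Apply Lemma \ref{threshold} to the
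functionals $\phi_{p_j}$ and to $\psi$. We get projections $c_j$ with
$\sum_j\psi(c_j)\le K$, where $K$ does not depend on the partition.

Let $g$ be unitary. Averaging over the unitaries $g\sum_j\pm p_j$ gives
$\sum_j\psi(T(gp_j)^*T(gp_j))\le\|T\|^2\|\psi\|$ and, by Proposition
\ref{regular}(i),
\[
 \operatorname{Re}\sum_j\tau(p_jg^*ST(gp_j))\ge\tfrac45.
\]
By Proposition \ref{regular}(iii) and the choice of the $c_j$,
\[
 \Bigl|\sum_j\tau\bigl(p_jg^*S(T(gp_j)(1-c_j))\bigr)\Bigr|^2
 \le\sum_j\|S(T(gp_j)(1-c_j))p_j\|_2^2\le\tfrac4{100}.
\]
Subtract, apply $m_g$, and use (\ref{Gamma}) and (\ref{factor}):
\[
 \tfrac35\le\Bigl|\sum_j\tau(p_j\Gamma(c_j))\Bigr|
 \le K^{1/2}\Bigl(\sum_j\|R(p_j)^*\zeta\|^2\Bigr)^{1/2}.
\]
This holds for every partition. By Lemma \ref{partition}, applied to
$x\mapsto R(x)^*\zeta$ with values in the conjugate Hilbert space,
$\int\|R(g)^*\zeta\|^2\,d\mu^n(g)$ does not tend to zero. Together with
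(\ref{ac}), this gives (\ref{delta}).

\emph{Step 3.} For $c\in\N$, the map $\Psi_c(z)=\Gamma(cR(z)^*)^*$ is linear and
normal on $\M$. Put $\Phi(c)=(m'_g\,g^*\Psi_c(g))^*$. By (\ref{factor}) and
Theorem \ref{liouville},
\begin{equation}\label{Phi}
 m'_g\,\varphi(R(gx)\,c\,R(gy)^*)=m'_g\,\tau\bigl(x\,(g^*\Psi_c(gy))^*\bigr)
 =\tau(x\Phi(c)y^*)
\end{equation}
for $x,y\in\M$. It follows that
$\sum_{k,l}\tau(x_k\Phi(c_kc_l^*)x_l^*)\ge0$ for all finite families, so
$\Phi\colon\N\to\M$ is completely positive. Also
\[
 |\tau(\Phi(c))|\le\sup_g\|\Gamma(cR(g)^*)\|_2\le\|R\|\,\psi(cc^*)^{1/2},
\]
so $\Phi$ is normal. For $u\in\Lambda$, let $\lambda(u)$ be the norm of the
functional $\tau(u\Phi(\cdot))$ on $\N$. We claim that
\begin{equation}\label{nomix}
 \liminf_n\int\lambda\,d\mu^{2n}>0.
\end{equation}

Fix $n$, let $h$ and $h'$ be independent with law $\mu^n$, and put
\[
 Y_{k,g}=\E_h\,T(kh)R(gh)^*\in\N e\qquad(k,g\in\Lambda).
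\]
Use in turn $m'*\mu^n=m'$, (\ref{factor}), (\ref{Gamma}), and Proposition
\ref{regular}(ii):
\[
 \delta=m'_g\,\E_h\,\tau\bigl(gh\,\Gamma(R(gh)^*)\bigr)
 =m'_g\,m_k\,\tau(gk^*SY_{k,g})
 \le\bigl(m'_g\,m_k\,\psi(Y_{k,g}^*Y_{k,g})\bigr)^{1/2}.
\]
The $Y_{k,g}$ are bounded by $\|T\|\|R\|$. So, by (\ref{ac}),
$m'_g\,m_k\,\varphi(Y_{k,g}^*Y_{k,g})$ is bounded below by a positive constant
independent of $n$. On the other hand, put $c_{h,h'}=m_k\,T(kh')^*T(kh)$. Then
(\ref{Phi}) gives
\[
 m'_g\,m_k\,\varphi(Y_{k,g}^*Y_{k,g})
 =\E_{h,h'}\,\tau(h^*h'\Phi(c_{h,h'}))\le\|T\|^2\int\lambda\,d\mu^{2n}.
\]
This proves (\ref{nomix}).

\emph{Step 4.} The Stinespring construction for $\Phi$ gives a Hilbert space
with a normal representation of $\N$, a commuting normal anti-representation $r$
of $\M$, and a vector $\theta$ such that
$\langle r(x)c\theta,\theta\rangle=\tau(x\Phi(c))$. Let $\Q$ be the commutant of
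$\N$ on this space. Let $\alpha\in L^2(\Q)$ be the positive vector which defines
the same functional on $\Q$ as $\theta$.

The $\Q$-modules generated by $\theta$ and by $\alpha$ are isomorphic. So, for
each contraction $c\in\N$, there is a contraction $b\in\Q$ such that
$\langle zc\theta,\theta\rangle=\langle z\alpha,\alpha b\rangle$ for all
$z\in\Q$. The Cauchy--Schwarz inequality for the form
$\langle z\alpha,\alpha b\rangle$ gives
\[
 \lambda(u)^2\le\|\alpha\|^2\,\langle r(u)\alpha r(u)^*,\alpha\rangle
 \qquad(u\in\Lambda).
\]
The operator $\beta\mapsto\sum_u\mu(u)\,r(u)\beta r(u)^*$ on $L^2(\Q)$ is a
positive contraction. Its powers converge strongly to the projection onto the
vectors which commute with $r(\Lambda)$. By (\ref{nomix}), this projection is
non-zero. As $\Lambda$ is dense, $L^2(\Q)$ contains a non-zero vector commuting
with $r(\M)$. By Lemma \ref{central}, a non-zero direct summand of $r(\M)$ is
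the range of a normal conditional expectation on a corner of $\Q$. Since $\Q$ is
anti-isomorphic to a corner of $\N\vt\LL(\HH)$ for some $\HH$, passing to
opposite algebras completes the proof.
\end{proof}

\section{Amenable operator algebras as Banach spaces}

\begin{proof}[Proof of Theorem \ref{main}]
The hypothesis passes from $\M$ to the range of any normal bounded projection.
In particular, it passes to direct summands. The properly infinite part of $\M$
is injective by Proposition \ref{infinite}.

Suppose that the finite part is not injective. Then it has a non-injective
direct summand with a faithful normal tracial state. This summand is generated
by the upward directed family of its subalgebras with separable predual, so one
of these is not injective. Discarding its largest injective summand, we obtain a
non-zero algebra $\M_1$ with separable predual and without non-zero injective
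corners. It is of type $\mathrm{II}_1$, and it is the range of a normal
contractive projection on $\M$. By Theorem \ref{embed}, $\M_1$ has a non-zero
injective corner, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
If $\A$ is isomorphic to a complemented subspace of $\B$, then $\A^*$ is
isomorphic to a complemented subspace of $\B^*$. Apply Theorem \ref{main} to
$\A^{**}$ and $\B^{**}$.
\end{proof}

Combined with Kirchberg's theorem quoted in the introduction, this yields a
description of amenability in which no algebraic structure appears:

\begin{corollary}
For a separable $C^*$-algebra $\A$, the following are equivalent:
\begin{enumerate}
\item $\A$ is amenable.
\item $\A$ is isomorphic to a complemented subspace of the CAR algebra.
\end{enumerate}
If $\A$ is not of type I, they hold if and only if $\A$ is isomorphic to the CAR
algebra.
\end{corollary}

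\begin{proof}
If $\A$ is amenable, then its direct sum with the CAR algebra is isomorphic to
the CAR algebra by \cite{Kir}, and so is $\A$ itself if it is not of type I. The
converses follow from Corollary \ref{maincor}.
\end{proof}

An inner amenable locally compact group $G$ is amenable if and only if $VN(G)$
is Connes-amenable (\cite{LP}; see also \cite[Section 5]{Run}). Since the
predual of $VN(G)$ is the Fourier algebra $A(G)$, Theorems \ref{main} and
\ref{proj} give:

\begin{corollary}
For an inner amenable locally compact group $G$, for instance a discrete group,
the following are equivalent:
\begin{enumerate}
\item $G$ is amenable.
\item $VN(G)$ is complemented in $\LL(L^2(G))$.
\item $A(G)$ is isomorphic, as a Banach space, to a complemented subspace of the
predual of a Connes-amenable von Neumann algebra.
\end{enumerate}
\end{corollary}

Theorem \ref{embed} also separates non-amenable algebras from one another.

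\begin{corollary}
Let $\M$ and $\N$ be $\mathrm{II}_1$ factors with separable preduals. If $\M_*$
is isomorphic to a complemented subspace of $\N_*$, then $\M$ is
$^*$-isomorphic to a subfactor of a finite amplification of $\N$ or of
$\N^\op$.
\end{corollary}

\begin{proof}
Let $E$ be the expectation from Theorem \ref{embed}, with range $p\M p$. Its
domain is semifinite, and the density of $\tau\circ E$ commutes with $p\M p$.
Cut down by a non-zero spectral projection of finite trace of this density, and
then by a minimal central projection. This embeds $p\M p$ into a finite
amplification of $\N$ or $\N^\op$. Now amplify.
\end{proof}

\begin{example}
Let $\mathfrak R$ be the hyperfinite $\mathrm{II}_1$ factor. The preduals of
\[
 \mathfrak R,\qquad VN(\free_2),\qquad VN(\free_2)\vt\mathfrak R,\qquad
 VN(SL(3,\mathbb Z))
\]
are pairwise non-isomorphic. Indeed, only the first algebra is injective. The
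third does not embed into an amplification of the second, by solidity
(\cite{Oz04}). The fourth has property (T), and so does not embed into an
amplification of any of the others, which have the Haagerup property
(\cite{CJ}).
\end{example}

\begin{remark}
In Theorem \ref{main}, the preduals cannot be replaced by the algebras
themselves, because $VN(\free_2)$ is isomorphic to $\LL(\ell^2)$
(\cite{Pis20}). Our proofs use both maps of the factorization $ST=\id$. They
leave open whether $\M$ must be Connes-amenable when $\M_*$ is merely isomorphic
to a subspace of the predual of a Connes-amenable algebra.
\end{remark}

\end{document}
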